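\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Singular solutions in two complex variables]{Singular solutions of fully nonlinear elliptic equations in two complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Nirenberg's regularity theorem for fully nonlinear equations in two variables has no complex analogue. There is a smooth, uniformly elliptic equation in $\C^2$, involving only the complex Hessian, with a homogeneous solution which is not twice differentiable. Another such equation has a solution whose gradient is not Lipschitz. The dimension is optimal. The solutions are obtained by gluing two explicit solutions defined in cones, and the obstructions to gluing are removed by varying the operator.
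\end{abstract}

\maketitle

\section{Introduction and main results}

This article concerns interior singularities of viscosity solutions of
\begin{equation}\label{eq}
F(H[u])=0,\qquad H[u]:=4\big(u_{z_j\bar z_k}\big)_{j,k=1}^m,
\end{equation}
in $\C^m$, where $F$ is a smooth, uniformly elliptic function on the Hermitian matrices. When $m=1$, \eqref{eq} says that $\Delta u$ is constant. We prove that solutions can be singular as soon as $m=2$.

\medskip

Homogeneous solutions are the basic models for singularities of fully nonlinear equations. Armstrong, Sirakov and Smart \cite{ASS1,ASS2} constructed and classified the ones which have a sign, in the punctured space and in cones, for positively homogeneous Bellman--Isaacs operators. They used them to describe isolated singularities of solutions bounded on one side. The singularities which obstruct $C^2$ regularity lie beyond that theory, since the relevant profiles change sign and cannot be produced by the maximum principle. Here the first question is in which dimensions they occur at all.

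For real equations $F(D^2u)=0$ there are none in the plane, by Nirenberg's theorem \cite{Ni}. Nonclassical solutions were found by Nadirashvili and Vl\u{a}du\c{t} \cite{NV1} in $\R^{12}$, by Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV} in $\R^5$, and very recently by Kim \cite{K} in $\R^4$. Viewed as functions of $\re z$, these give singular solutions of \eqref{eq} for $m\geq4$. To our knowledge no example has been published for $m=2$ or $m=3$, and by Nirenberg's theorem this device cannot work for $m=2$. In the positive direction, $C^{2,\alpha}$ estimates hold for concave operators (see \cite{CC,TWWY}) and for certain operators of twisted type \cite{SW,Co}.

\medskip

There are good reasons to hope for regularity when $m=2$. As in the real plane, the Hessian is a $2\times2$ matrix whose determinant is a null Lagrangian, and ellipticity makes this determinant coercive on differences of solutions. Donaldson \cite{D} used this structure to study closed two-forms on four-manifolds which satisfy a pointwise constraint with \emph{negative chords}. For bounded solutions he proved an a priori $W^{1,2}$ estimate, and estimates of all orders under a smallness condition on the mean oscillation. Equation \eqref{eq} in $\C^2$ is the case of his problem in which the form has type $(1,1)$ and the constraint has constant coefficients.

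\subsection{Existence of homogeneous singular solutions}

Let $\Hm$ be the space of $2\times2$ Hermitian matrices. We call $F:\Hm\to\R$ \emph{uniformly elliptic} if, for some $0<\lambda\leq\Lambda$,
\[
\lambda\trace N\leq F(H+N)-F(H)\leq\Lambda\trace N\quad\mbox{for all}\ H,N\in\Hm,\ N\geq0.
\]
(This sign convention is opposite to that of \cite{ASS2}.) Then \eqref{eq} is a uniformly elliptic equation in $\R^4$ in the usual sense.

\begin{thm}\label{main}
There exist a uniformly elliptic $F\in C^\infty(\Hm)$ and a viscosity solution $u\in C^{1,1}(\C^2)\cap C^\infty(\C^2\setminus\{0\})$ of \eqref{eq} in $\C^2$ such that
\[
u(\tau\zeta)=\tau^2u(\zeta)\quad\mbox{for all}\ \tau>0,\ \zeta\in\C^2,
\]
and $H[u]$ is not constant. In particular, $u$ is not twice differentiable at the origin.
\end{thm}

Adding the remaining diagonal entries to $F$, we obtain the following.

\begin{cor}
Smooth, uniformly elliptic equations \eqref{eq} admit nonclassical viscosity solutions in $\C^m$ if and only if $m\geq2$.
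\end{cor}

After adding a multiple of $|\zeta|^2$ to $u$ and translating $F$, the form $i\partial\bar\partial u$ is a discontinuous K\"ahler metric, comparable to the flat one, which satisfies a smooth constraint with negative chords. Thus bounded weak solutions of Donaldson's equations need not be continuous, even in the flat, integrable case.

\subsection{Two refinements}

The singularity can be strong enough to destroy $C^{1,1}$ regularity. We write $\zeta=(z,w)$.

\begin{thm}\label{logthm}
There exist a uniformly elliptic $F\in C^\infty(\Hm)$, a number $\delta\neq0$ and a function $v$, homogeneous of degree two and smooth away from the origin, such that
\[
u(\zeta)=v(\zeta)+\delta\,\re(zw)\log|\zeta|
\]
is a viscosity solution of \eqref{eq} in $\C^2$. It is not $C^{1,1}$ near the origin.
\end{thm}

\begin{thm}\label{anal}
In Theorems \ref{main} and \ref{logthm}, the solution may be taken to be real analytic in $\C^2\setminus\{0\}$.
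\end{thm}

The reader should be aware that the homogeneous case of Theorem \ref{anal} contradicts \cite[Theorem 1]{NV2}. That theorem states that a real analytic solution of a uniformly elliptic equation in $\R^4\setminus\{0\}$, homogeneous of degree two, is a quadratic form. We have not located the faulty step in \cite{NV2}, and we use nothing from that paper. The only nonperturbative part of our proof is the explicit calculation in Section \ref{capsec}. In $\R^3$ the corresponding rigidity statement is proved in \cite{HNY}.

Our construction does not give operators which are positively homogeneous or unitarily invariant. Moreover, in all our examples the \emph{complex} Hessian is bounded, and we leave open whether it can be unbounded in $\C^2$.

\subsection{Strategy of proof}

In \cite{NV1,NTV,K} one writes down a function, checks that the differences of its Hessians are indefinite, and then chooses $F$ to vanish on these Hessians. This succeeds because the Hessians form a set of high codimension. In our problem there is no such room. The level set $\{F=0\}\subset\Hm$ is a graph over $\R^3$, so $H[u]$ maps $S^3$ into a copy of $\R^3$. This map cannot be an embedding, and its overlapping sheets must lie on the same hypersurface. We therefore have to solve a differential equation.

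We begin with $|z||w|$, which solves an elliptic equation away from the two axes and is invariant under $(z,w)\mapsto(\tau z,w/\tau)$. We remove its singularity along $\{z=0\}$ by means of the term $\re(z^2\bar w)/|w|$. (The numerator is, up to a constant, the restriction to a hyperplane of the Cartan cubic used in \cite{NTV}.) The result is a solution in the cone $\{w\neq0\}$, for which a circle symmetry and a reflection force the two sheets of the Hessian map to coincide. Exchanging $z$ and $w$ gives a solution in $\{z\neq0\}$ with a different circle symmetry. We join the two along a long neck modelled on $|z||w|$.

The linearized operator has no maximum principle on homogeneous functions, and it may have a cokernel. We show by unique continuation that variations of the \emph{operator} always span this cokernel. The rest of the gluing follows the familiar scheme of geometric analysis; compare the use of extra parameters in \cite{Ka}. A quadratic form multiplied by a logarithm, and the simultaneous perturbation of operator and solution, both appear in \cite{K}.

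\subsection{Organization of the article}

Section \ref{prelim} collects notation and elementary facts. The solution in the cone is built in Section \ref{capsec}, and its linearization is studied in Section \ref{linsec}. The three theorems are proved in Section \ref{gluesec}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

The entries of a matrix $H\in\Hm$ are always denoted by
\[
H=\begin{pmatrix}a&Z\\ \bar Z&b\end{pmatrix},\qquad S:=|Z|^2,
\]
and those of $H'$ by $a',b',Z'$. We write $DF(H)>0$ if $DF(H)N>0$ for every nonzero $N\geq0$. For a function $F=f(a,b,S)$, this means that
\begin{equation}\label{ell}
f_a+f_b>0\quad\mbox{and}\quad f_af_b>Sf_S^2.
\end{equation}
A set $\K\subset\Hm$ has \emph{negative chords} if $\det(H-H')<0$ for all distinct $H,H'\in\K$. Both notions are preserved by complex linear changes of variables and by positive scalings. For $r>0$ we put
\[
D_r:=\diag(r^{1/2},r^{-1/2}).
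\]

We use the coordinates
\[
z=\rho e^{i\phi},\quad w=te^{i\chi},\quad r=\rho/t,\quad\sigma=\log r,\quad\psi=2\phi-\chi,
\]
and write $E:=r\,\frac{d}{dr}$. The word \emph{homogeneous} means positively homogeneous of degree two. A function on $\C^2$ or on $\Hm$ is \emph{even} if it is invariant under complex conjugation of all coordinates or entries. If $u$ and $F$ are even, then so is $F(H[u])$.

The complex Hessian of $\rho t$ has entries $a=1/r$, $b=r$ and $Z=e^{i(\chi-\phi)}$. Its values form the set
\[
\K_\infty:=\{a>0,\ ab=S=1\},
\]
which has negative chords because $b$ is a decreasing function of $a$ on it.

\subsection{Sets with negative chords}

The first lemma is used in each of our compactness arguments.

\begin{lem}\label{near}
Suppose that $F_j\to F$ in $C^1$ near $H_0$ and $DF(H_0)>0$. If $H_j\neq H_j'$ both converge to $H_0$ and $F_j(H_j)=F_j(H'_j)$, then $\det(H_j-H_j')<0$ for large $j$.
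\end{lem}

\begin{proof}
If the determinant is nonnegative, then $H_j-H_j'$ is semidefinite. For large $j$, the function $F_j$ is then strictly monotone on the segment from $H_j$ to $H'_j$.
\end{proof}

The second is a version of the extension principle of \cite{NV1}; see also \cite[Section 2]{K}.

\begin{lem}\label{extend}
Let $\K\subset\Hm$ be compact with negative chords. Suppose that $F_0$ is smooth near $\K$, and that $F_0=0$ and $DF_0>0$ on $\K$. Then some uniformly elliptic $F\in C^\infty(\Hm)$ vanishes on $\K$.
\end{lem}

\begin{proof}
Write $H=\tau I+X$ with $X$ traceless, and identify $X$ with a point of $\R^3$ in such a way that $\det H=\tau^2-|X|^2$. By compactness and Lemma \ref{near}, the part of $\{F_0=0\}$ lying in a small neighborhood of $\K$ has negative chords. It is therefore the graph $\tau=h(X)$ of a smooth function on an open set, with $|Dh|<1$ and $|h(X)-h(X')|<|X-X'|$ for $X\neq X'$. On a compact neighborhood $V$ of the projection of $\K$, the function $h$ has a Lipschitz constant $\theta<1$.

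Let $h_1$ be a $\theta$-Lipschitz extension of $h|_V$ to $\R^3$ and $h_2$ a mollification of $h_1$. Let $\xi$ be a cutoff supported in the interior of $V$ and equal to $1$ on the projection of $\K$. Then $h_3:=\xi h_1+(1-\xi)h_2$ is smooth and, for a sufficiently fine mollification,
\[
|Dh_3|\leq\theta+|D\xi|\,|h_1-h_2|\leq\tfrac12(1+\theta).
\]
Since $|X|\leq\tau$ for nonnegative matrices, $F:=\tau-h_3(X)$ is uniformly elliptic.
\end{proof}

\subsection{Several known results}

Let $\mathcal X$ be a manifold which, outside a compact set, is a half-cylinder $(\sigma_0,\infty)\times\mathbb T^2$ with the product metric. Let $\varrho$ be a smooth positive function equal to $e^\sigma$ on the end. We write $W^k$ for the Sobolev space $W^{k,2}$, and set $W^k_\omega:=\{v:\varrho^{\omega}v\in W^k\}$.

\begin{prop}[Lockhart and McOwen \cite{LM}]\label{fred}
Let $L$ be a second-order elliptic operator on $\mathcal X$ with smooth coefficients. Suppose that on the end its coefficients converge exponentially, with all derivatives, to those of an elliptic operator $L_\infty$ with constant coefficients. If $L_\infty$ annihilates no function $e^{\xi\sigma+i(l\phi+k\chi)}$ with $l,k\in\mathbb Z$ and $\re\xi=-\omega$, then $L:W^4_\omega\to W^2_\omega$ is Fredholm.
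\end{prop}

We also need three classical facts.
\begin{itemize}
\item On a connected manifold, a solution of a homogeneous linear second-order elliptic equation with smooth real coefficients which vanishes on an open set vanishes identically \cite{Ar}.
\item A $C^{2,\alpha}$ solution of a smooth elliptic equation is smooth, and it is real analytic if the equation is \cite{Mo}.
\item If $u\in W^{2,p}_{\rm loc}(\R^n)$, $p>n$, solves a uniformly elliptic equation $F(D^2u)=0$ almost everywhere, then it is a viscosity solution. This follows from Bony's maximum principle \cite{Bo}.
\end{itemize}

\section{A solution in the cone $\{w\neq0\}$}\label{capsec}

The purpose of this section is to prove the following result.

\begin{prop}\label{cap}
There exist a function $u_*=t^2\big(A(r)+M(r)\cos\psi\big)$, smooth in $\{w\neq0\}$, and a smooth function $F_*$ of $(a,b,S)$ with these properties.
\begin{enumerate}
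\item[(i)] $F_*(H[u_*])=0$ and $DF_*(H[u_*])>0$ in $\{w\neq0\}$.
\item[(ii)] The set of values of $H[u_*]$ has negative chords, and $a>0$ on it.
\item[(iii)] For large $r$ we have $u_*=\rho t+c_0t^2\cos\psi$ with $c_0>0$, and in this region $(a,b,S)$ determines $(r,\cos\psi)$.
\item[(iv)] Where $a>0$, $b/a$ is large, and $ab$ and $S$ are close to $1$,
\[
F_*=ab-\Phi(\log(b/a),S).
\]
Here $\Phi(\ell,S)-\Phi_\infty(S)=O(e^{-\ell})$ with all derivatives, where $\Phi_\infty$ is smooth, $\Phi_\infty(1)=1$ and $\Phi_\infty'(1)=-\frac14$.
\end{enumerate}
\end{prop}

\subsection{The ansatz}

We have
\[
2\partial_z=e^{-i\phi}\rho^{-1}(\rho\partial_\rho-i\partial_\phi),\qquad 2\partial_{\bar w}=e^{i\chi}t^{-1}(t\partial_t+i\partial_\chi).
\]
Hence the complex Hessian of $t^2(A(r)+M(r)\cos\psi)$ is given by
\begin{equation}\label{hess}
\begin{aligned}
a&=r^{-2}\big(E^2A+(E^2-4)M\cos\psi\big),\\
b&=(E-2)^2A+(E-1)(E-3)M\cos\psi,\\
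Z&=e^{i(\chi-\phi)}r^{-1}\big(E(2-E)A+(2+2E-E^2)M\cos\psi+i(4-E)M\sin\psi\big).
\end{aligned}
\end{equation}
We prescribe $A$ through the function $g:=r^{-2}E(2-E)A$. Put
\[
g_0(r):=\frac{r^2}{(1+r^2)^{2/3}},\qquad\gamma_0:=\frac{Eg_0}{g_0}=2-\frac{4r^2}{3(1+r^2)}.
\]
Let $R$ be large and $R_1:=\frac{11}{10}R$. Choose a smooth function $\gamma$ such that
\[
-1\leq\gamma\leq\gamma_0,\qquad\gamma=\gamma_0\ \mbox{on}\ (0,R],\qquad\gamma=-1\ \mbox{on}\ [R_1,\infty).
\]
Define $g$ by $Eg=\gamma g$ and $g=g_0$ on $[0,R]$. Then $g\leq g_0\leq r$. The function $rg$ is nondecreasing, and it equals a constant $\mu\geq Rg_0(R)$ on $[R_1,\infty)$. Consequently, for large $R$,
\begin{equation}\label{gb}
g\leq\mu/R\ \mbox{everywhere},\qquad g\geq5\ \mbox{on}\ [R,5R],
\end{equation}
and $\ep:=R/\mu\to0$ as $R\to\infty$.

Let $A$ be the solution of $E(2-E)A=r^2g$ which equals $\mu r$ on $[R_1,\infty)$. In the variable $s=r^2$ the equation reads $A_{ss}=-g/(4s)$, so $A$ is a smooth function of $s$ up to $s=0$.

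Next, fix a smooth positive function $m$, independent of $R$, such that $m(r)=r^2$ on $(0,5]$, $m$ is constant on $[6,\infty)$, and $Em/m$ is nonincreasing. Set
\[
u_0:=t^2\big(A(r)+R^2m(r/R)\cos\psi\big).
\]
This function is smooth in $\{w\neq0\}$, because $t^2r^2\cos\psi=\re(z^2\bar w)/|w|$. We will see that it has all the required properties, except that the equation degenerates on $\{z=0\}$.

\subsection{The region $r\leq5R$}

Here $M=r^2$, and \eqref{hess} becomes
\begin{equation}\label{inner}
a=\alpha(r),\qquad b=\beta(r)-r^2\cos\psi,\qquad S=r^2(g^2+4g\cos\psi+4),
\end{equation}
where $\alpha:=r^{-2}E^2A$ and $\beta:=(E-2)^2A$ satisfy
\begin{equation}\label{ab}
E\alpha=-(2+\gamma)g,\qquad E\beta=-r^2\gamma g.
\end{equation}
Thus $\alpha$ is strictly decreasing. For $r\geq R_1$ we have $\alpha=\mu/r$ and $\beta=\mu r$. Eliminating $\psi$ from \eqref{inner}, we find
\begin{equation}\label{eqk}
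S=4g\,(k-b),\qquad k:=\beta+\frac{r^2g}{4}+\frac{r^2}{g}.
\end{equation}
By \eqref{ab}, for $r>0$,
\begin{equation}\label{Ek}
Ek=r^2\Big(\frac{(2-3\gamma)g}{4}+\frac{2-\gamma}{g}\Big)>\frac{r^2g}{4}\,(2-3\gamma)^+.
\end{equation}
The inequality is clear where $\gamma\leq\frac23$. Elsewhere it follows from
\[
(3\gamma-2)g^2\leq(3\gamma_0-2)r^2=\frac{4r^2}{1+r^2}<4(2-\gamma_0)\leq4(2-\gamma).
\]
We also note that, by \eqref{gb},
\begin{equation}\label{Sb}
S\leq r^2(g+2)^2\leq2r^2g^2\quad\mbox{for}\ R\leq r\leq5R.
\end{equation}

Since $r$ is a function of $a$, the identity \eqref{eqk} is an equation $S-\Sigma(a,b)=0$ for $u_0$. We compute
\[
\Sigma_b=-4g,\qquad\Sigma_a=-\frac{\gamma S+4g\,Ek}{(2+\gamma)g},
\]
and therefore
\begin{equation}\label{Q}
Q:=\Sigma_a\Sigma_b-S=\frac{16g\,Ek-(2-3\gamma)S}{2+\gamma}.
\end{equation}

\begin{lem}\label{in}
We have $Q>0$ for $0<r\leq5R$. The values of $H[u_0]$ on $\{r\leq5R\}$ form a set with negative chords.
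\end{lem}

\begin{proof}
Since $\gamma>\frac23$ on $(0,R]$, the first assertion follows from \eqref{Ek} and \eqref{Sb}.

Let $H\neq H'$ be values taken at radii $r\leq r'$, and write $g'=g(r')$, $k'=k(r')$. If $r=r'$, then $a=a'$, and $Z\neq Z'$ by \eqref{inner}, so $\det(H-H')<0$. Suppose that $r<r'$, so that $a-a'>0$. By \eqref{eqk} and the Cauchy--Schwarz inequality,
\begin{align*}
\frac{\det(H-H')}{a-a'}&=k-k'+\frac{|Z'|^2}{4g'}-\frac{|Z|^2}{4g}-\frac{|Z-Z'|^2}{a-a'}\\
&\leq k-k'+|Z'|^2\Big(\frac1{4g'}-\frac{1}{4g+a-a'}\Big).
\end{align*}
The final bound holds also for $r=0$, where $Z=0$ and $b<k$. By \eqref{ab},
\[
4g+a-a'=4g'+J,\qquad J:=\int_{\log r}^{\log r'}(2-3\gamma)g\,d\sigma.
\]
If $J\leq0$ we are done, since $k<k'$.

Assume that $J>0$, so that $r'>R$. Let $\nu$ be the measure $(2-3\gamma)^+g\,d\sigma$ on $[\log r,\log r']$. It is supported where $e^\sigma\geq R$, and its mass $N$ is at least $J$. By \eqref{Ek} and \eqref{Sb}, it suffices to prove that
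\begin{equation}\label{goal}
I:=\int\Big(\frac{e^{\sigma}}{r'}\Big)^2d\nu\geq\frac{2g'N}{4g'+N}.
\end{equation}
Put $\varkappa:=\frac{11}{10}$. If $r'\leq R_1$, then $I\geq\varkappa^{-2}N\geq N/2$, which gives \eqref{goal}.

If $r'>R_1$, let $q:=r'/\max\{r,R_1\}$. Write $N=N_1+N_2$, where $N_1$ is the mass of $\{e^\sigma<R_1\}$. Where $e^\sigma\geq R_1$ we have $d\nu=5\mu e^{-\sigma}d\sigma$. Integrating, and using \eqref{gb} to bound $N_1$, we obtain
\[
N_2=5g'(q-1),\qquad N_1\leq(5\varkappa\log\varkappa)\,g'q\leq g'q,\qquad qI\geq N_2+\frac{N_1}{\varkappa^2q}.
\]
In particular $4g'+N\geq4g'q$, so \eqref{goal} will follow from $qI\geq N/2$. This is clear if $\varkappa^2q\leq2$. If $\varkappa^2q>2$, then $N_2\geq5g'q(1-\varkappa^2/2)\geq N_1$, and it holds again.
\end{proof}

\subsection{The region $r\geq R_1$}

It is convenient to pass to the rescaled function
\begin{equation}\label{resc}
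\frac{u_0(Rz,w)}{\mu R},
\end{equation}
which equals $\rho t+\ep t^2m(r)\cos\psi$ for $r\geq\frac{11}{10}$.

\begin{lem}\label{out}
Let $\ep$ be small. In $\{r\geq\frac{11}{10}\}$, the function $\rho t+\ep t^2m\cos\psi$ solves an equation $f:=ab-\Phi(\log(b/a),S)=0$ with $Df>0$ along the solution, and its complex Hessians form a set with negative chords. Moreover, $\Phi$ has the asymptotics stated in Proposition \ref{cap}(iv), and $(a,b,S)$ determines $(r,\cos\psi)$.
\end{lem}

\begin{proof}
Put $\eta:=\ep m/r$ and $y:=\eta\cos\psi$. By \eqref{hess},
\begin{equation}\label{outer}
a=r^{-1}(1+a_1y),\qquad b=r(1+b_1y),\qquad S=(1+e_1y)^2+d_1^2(\eta^2-y^2).
\end{equation}
The coefficients are smooth functions of $\sigma$, independent of $\ep$, and
\[
(a_1,b_1,e_1,d_1)=(-4,3,2,4)\quad\mbox{for}\ r\geq6.
\]
With $p:=Em/m\in[0,2]$ we have
\[
e_1=3-\frac{(E-1)^2m}{m}=3-(p-1)^2-Ep\geq2,\qquad a_1+b_1=3-2e_1.
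\]

Regard $\sigma\geq-1$ and $y$ as independent variables in \eqref{outer}, with $|y|$ less than a small constant. The equation $\ell=\log(b/a)$ can be solved for $\sigma$. After this substitution, $\partial S/\partial y$ at fixed $\ell$ is close to $2e_1$. Hence $(\ell,S)$ are coordinates, and $ab=\Phi(\ell,S)$ for $\ell\geq0$ and $S$ in a fixed neighborhood of $1$. The derivatives of $\Phi$ are bounded uniformly in $\ell$ and $\ep$. On the solution we have $|y|\leq C\ep$, and so
\[
\Phi_\ell=O(\ep),\qquad\Phi_S=\frac{a_1+b_1}{2e_1}+O(\ep)=-1+\frac{3}{2e_1}+O(\ep).
\]
Thus $|\Phi_S|$ is bounded by a constant less than $1$, while $f_a=r(1+O(\ep))$ and $f_b=r^{-1}(1+O(\ep))$. This gives \eqref{ell}, with a uniform margin.

For $r\geq6$ we have $\eta=c_0/r$ with $c_0>0$, and
\[
ab=(1-4y)(1+3y),\qquad S=1+4y-12y^2+16c_0^2e^{-\ell}\,\frac{1+3y}{1-4y}.
\]
So $\Phi$ is a smooth function of $(e^{-\ell},S)$, and the asymptotics follow.

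Finally, suppose that along a sequence $\ep\to0$ there are values $H\neq H'$, taken at radii $r\leq r'$, with $\det(H-H')\geq0$. The ratio $r'/r$ is bounded, since otherwise $a>a'$ and $b<b'$. Along a subsequence, $D_rHD_r$ and $D_rH'D_r$ converge to points of $\K_\infty$, and these must coincide. Near the common limit, the functions $N\mapsto f(D_r^{-1}ND_r^{-1})$ converge in $C^1$, along a further subsequence, to a function with positive derivative. This contradicts Lemma \ref{near}.
\end{proof}

We now fix $R$ so large that both lemmas apply and $\ep$ is small. Then the set of \emph{all} values of $H[u_0]$ has negative chords. Indeed, the only pairs not yet covered have $r\leq R_1$ and $r'\geq5R$. For these, $a\geq\mu/R_1>a'$, while \eqref{gb}, \eqref{inner} and \eqref{ab} give
\[
b\leq\mu R_1+\frac{\mu}{R}R_1^2+R_1^2<3\mu R<b'.
\]

\subsection{Correction on the axis}

\begin{proof}[Proof of Proposition \ref{cap}]
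Let $\xi(r)$ be a cutoff which equals $1$ near $0$ and vanishes for $r\geq1$. For small $\kappa>0$, set
\[
u_\kappa:=u_0+\kappa\,t^2r^4\xi(r)\cos\psi.
\]

\emph{Step 1: ellipticity.} In $\{r\leq5R\}$ we use the variables $s=r^2$ and $x=s\cos\psi$, which range over the triangle $\Delta:=\{|x|\leq s\leq25R^2\}$. For the coefficient $M$ of $u_\kappa$, write $(2+2E-E^2)M=s\,e(s)$ and $(4-E)M=s\,d(s)$. Then $e(0)=d(0)=2$, and \eqref{hess} gives
\[
S=sg^2+2gex+sd^2+x^2\,\frac{e^2-d^2}{s}.
\]
Hence $a$, $b$ and $S$ extend to smooth functions of $(s,x,\kappa)$ near $\Delta\times\{0\}$. At the vertex,
\begin{equation}\label{vertex}
(a,b,S)=\big(\alpha(0)-2s+12\kappa x,\ \beta(0)-x,\ 4s\big)+O(s^2+x^2).
\end{equation}
For $\kappa=0$ the map $(s,x)\mapsto(a,b)=(\alpha,\beta-x)$ is a diffeomorphism near $\Delta$, and this persists for small $\kappa$. So $u_\kappa$ solves $S-\Sigma^\kappa(a,b)=0$ in $\{r\leq5R\}$, where $\Sigma^\kappa$ is smooth jointly in $(a,b,\kappa)$ and $\Sigma^0=\Sigma$.

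Let $Q^\kappa:=\Sigma^\kappa_a\Sigma^\kappa_b-S$. By \eqref{vertex}, at the vertex we have $\Sigma_a^\kappa=-2$, $\Sigma^\kappa_b=-24\kappa$ and $Q^\kappa=48\kappa$. It follows that
\[
Q^\kappa=Q+\kappa\,(48+O(s))\quad\mbox{on}\ \Delta.
\]
By Lemma \ref{in}, $Q^\kappa>0$ on $\Delta$ for small $\kappa>0$. Also $\Sigma_a+\Sigma_b<0$ on $\Delta$, and the same is then true of $\Sigma^\kappa$. Thus \eqref{ell} holds.

\smallskip

\emph{Step 2: chords near the axis.} By \eqref{vertex}, the equation can be written near the vertex as $a=\Psi(b,S)$, where $(b,S)$ ranges over a small neighborhood of $(\beta(0),0)$ independent of $\kappa$. We claim that
\begin{equation}\label{psi}
-\Psi_b-S\Psi_S^2=\frac{Q^\kappa}{(\Sigma_a^\kappa)^2}>0
\end{equation}
at all points of this neighborhood with $S\geq0$, including those which do not come from $\Delta$. For $\kappa=0$, the condition $S\geq0$ means $s\geq0$. Formula \eqref{Q} is valid for every $x$, and it gives $Q\geq0$ because $\gamma>\frac23$. As a function of $(b,S,\kappa)$, the quotient $(Q^\kappa-Q)/\kappa$ is smooth and equals $48$ at the vertex. This proves \eqref{psi}.

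Let $H\neq H'$ be values of $H[u_\kappa]$ in this neighborhood. If $b=b'$, then $Z\neq Z'$ and $\det(H-H')<0$. If $b'>b$, we differentiate $\Psi(b,|Z|^2)$ along the segment from $(b,Z)$ to $(b',Z')$. By \eqref{psi},
\[
a'-a<\sup_{\tau\geq0}\big(2\tau|Z'-Z|-\tau^2(b'-b)\big)=\frac{|Z'-Z|^2}{b'-b}.
\]
So again $\det(H-H')<0$.

\smallskip

\emph{Step 3: the remaining chords.} Suppose that along a sequence $\kappa\to0$ there are values $H\neq H'$ of $H[u_\kappa]$, taken at radii $r\leq r'$, with $\det(H-H')\geq0$. Then $r\leq1$. Moreover $r'$ is bounded, since otherwise $a>a'$ and $b<b'$. Along a subsequence, $H$ and $H'$ converge to values of $H[u_0]$, which must coincide. Then $r$ and $r'$ have the same limit. If it is zero we contradict Step 2, and if it is positive we contradict Lemma \ref{near}.

\smallskip

\emph{Step 4: conclusion.} Fix a small $\kappa>0$, and let $u_*$ be $u_\kappa$ rescaled as in \eqref{resc}. We have one equation for $u_*$ in $\{r\leq5\}$ and another in $\{r\geq\frac{11}{10}\}$. Extend both, by cutoffs, to smooth functions of $(a,b,S)\in\R^3$. In the overlap we have $a=1/r$. For smaller $r$ we have $a>\frac12$, and for larger $r$ we have $0<a<\frac13$. Let $F_*$ be obtained by joining the two functions with a partition of unity in the variable $a$, with transition in $[\frac13,\frac12]$. In the overlap both functions vanish on $H[u_*]$, so there $DF_*$ is a convex combination of their derivatives. Properties (i)--(iv) follow.
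\end{proof}

\section{The linearized operator}\label{linsec}

Let $\mathcal X$ be the quotient of $\{w\neq0\}$ by dilations. It is an open solid torus, with coordinates $(\sigma,\phi,\chi)$ away from the circle $\{z=0\}$. We give it a metric, invariant under conjugation, which equals $d\sigma^2+d\phi^2+d\chi^2$ for $r\geq2$. Fix a smooth positive function $\varrho(r)$ which is constant near $0$ and equals $r$ for $r\geq2$.

Every homogeneous function on $\{w\neq0\}$ can be written as $t^2\varrho v$, with $v$ a function on $\mathcal X$. For $r\geq2$, the entries of the normalized Hessian $D_\varrho H[t^2\varrho v]D_\varrho$ are
\begin{equation}\label{norm}
\begin{gathered}
\big((1+\partial_\sigma)^2+\partial_\phi^2\big)v,\qquad\big((1-\partial_\sigma)^2+\partial_\chi^2\big)v,\\
e^{i(\chi-\phi)}(1+\partial_\sigma-i\partial_\phi)(1-\partial_\sigma+i\partial_\chi)v.
\end{gathered}
\end{equation}
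Define
\[
Lv:=DF_*(H[u_*])\,H[t^2\varrho v].
\]
This operator is elliptic. It commutes with conjugation and with the circle action $(z,w)\mapsto(e^{i\tau}z,e^{2i\tau}w)$. By \eqref{norm} and Proposition \ref{cap}(iii),(iv), its coefficients differ by $O(e^{-\sigma})$, with all derivatives, from those of
\begin{equation}\label{Linf}
L_\infty=\tfrac32\partial_\sigma^2+\partial_\phi^2+\partial_\chi^2+\tfrac12\partial_\phi\partial_\chi+\tfrac52.
\end{equation}
If $L_\infty e^{\xi\sigma+i(l\phi+k\chi)}=0$, then $3\xi^2=2l^2+2k^2+lk-5$ is an integer. Hence $\re\xi\neq\pm\frac18$, and Proposition \ref{fred} applies with $\omega=\pm\frac18$.

The map $H[u_*]:\mathcal X\to\Hm$ is proper, because $b\to\infty$ on the end. So $G(H[u_*])$ has compact support whenever $G$ does.

\begin{prop}\label{onto}
There are even functions $G_1,\ldots,G_n\in C_c^\infty(\Hm)$ such that, for $\omega=\pm\frac18$, the map
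\[
(v,c)\mapsto Lv+\sum_{j=1}^nc_jG_j(H[u_*])
\]
has a bounded right inverse from the even part of $W^2_\omega$ to the product of the even part of $W^4_\omega$ with $\R^n$.
\end{prop}

\begin{proof}
It is enough to treat each $\omega$ separately. On even functions, $L$ has closed range of finite codimension. If the assertion fails, then some nonzero continuous functional annihilates this range and all the functions $G(H[u_*])$ with $G$ even. Extending it by zero on odd functions, we obtain a nonzero even distribution $Y$ such that
\begin{equation}\label{ann}
L^{t}Y=0\quad\mbox{and}\quad\langle Y,G(H[u_*])\rangle=0\quad\mbox{for all}\ G\in C_c^\infty(\Hm).
\end{equation}
Here $L^t$ is the transpose of $L$. By ellipticity $Y$ is smooth, so \eqref{ann} holds also for continuous $G$ with compact support. We will show that $Y$ vanishes on an open set, which contradicts unique continuation.

For large $\sigma$, let $\theta:=\arg Z$. By \eqref{hess}, $\theta-(\chi-\phi)$ is a function of $(\sigma,\psi)$ which is $O(e^{-\sigma})$ with all derivatives. Since $(\phi,\chi)\mapsto(\psi,\chi-\phi)$ is an automorphism of the torus, $(\sigma,\psi,\theta)$ are coordinates far out on the end. We identify $Y$ with its density with respect to $d\sigma\,d\psi\,d\theta$.

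In this region $H[u_*]$ depends only on $(\sigma,\cos\psi,\theta)$, and by Proposition \ref{cap}(iii) it determines these quantities. By properness and Tietze's theorem, every continuous, compactly supported function of $(\sigma,\cos\psi,\theta)$ whose support lies far enough out is of the form $G(H[u_*])$. Thus \eqref{ann} implies that $Y$ is odd in $\psi$ for large $\sigma$. Conjugation acts by $(\psi,\theta)\mapsto(-\psi,-\theta)$, so $Y$ is also odd in $\theta$.

The circle action is translation in $\theta$. Therefore
\[
L^t=P_0+P_1\partial_\theta+P_2\partial_\theta^2,
\]
where $P_j$ is a real operator of order $2-j$ in $(\sigma,\psi)$, with coefficients independent of $\theta$. The part of the equation $L^tY=0$ which is even in $\theta$ reads
\begin{equation}\label{transport}
P_1(\partial_\theta Y)=0.
\end{equation}
Substituting $\partial_\phi=2\partial_\psi-\partial_\theta$ and $\partial_\chi=\partial_\theta-\partial_\psi$ in \eqref{Linf}, we see that the coefficient of $\partial_\psi$ in $P_1$ tends to $-\frac92$ as $\sigma\to\infty$. So for large $\sigma$ the surface $\{\psi=0\}$ is noncharacteristic for the first-order equation \eqref{transport}.

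On this surface $Y=0$, since $Y$ is odd in $\psi$, and hence $\partial_\theta Y=0$. Integrating along characteristics, we find that $\partial_\theta Y=0$ for all $\theta$ and all $(\sigma,\psi)$ in some open set. As $Y$ is odd in $\theta$, it vanishes there.
\end{proof}

\section{Proofs of the main results}\label{gluesec}

Throughout this section $T$ is a large parameter, and the positive constants $C$ and $c_1$ do not depend on it. Fix a smooth function $\vartheta:\R\to[0,1]$ which equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$. Put
\[
F_\infty:=ab-\Phi_\infty(S).
\]
Then $F_\infty=0$ and $DF_\infty>0$ on $\K_\infty$.

\subsection{The approximate solution}

Let $B:=\diag(e^{T/2},e^{-T/2})$. This map preserves $\rho t$ and translates $\sigma$ by $T$. Define
\[
u^-(\zeta):=u_*(B\zeta),\quad F^-(H):=F_*(B^{-1}HB^{-1}),\quad G^-_j(H):=G_j(B^{-1}HB^{-1}).
\]
Let $u^+$, $F^+$ and $G_j^+$ be obtained from these by exchanging $z$ and $w$. Then $F^\pm(H[u^\pm])=0$. For $c=(c_j^\pm)\in\R^{2n}$, set
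\begin{align*}
u_T&:=\vartheta(\sigma)u^-+(1-\vartheta(\sigma))u^+,\\
F_{T,c}&:=\vartheta(b-a)F^-+(1-\vartheta(b-a))F^++\sum_{j,\pm}c_j^\pm G_j^\pm.
\end{align*}
Both are even, and $u_T$ is homogeneous and smooth in $\C^2\setminus\{0\}$.

The map $B$ identifies the half $\{\sigma\leq0\}$ of $S^3=(\C^2\setminus\{0\})/\R_+$ with $\{\sigma\leq T\}\subset\mathcal X$. On this half we use the metric of $\mathcal X$, and we put
\[
m_T:=(t^2\varrho)\circ B,\qquad\varrho_T:=e^{-T}\varrho(e^Tr).
\]
We extend the metric and $m_T$ to the other half so that they are symmetric under the exchange of $z$ and $w$. We extend $\varrho_T$ so that this exchange turns it into $1/\varrho_T$. The region $\{|\sigma|\leq T-1\}$ is then a flat cylinder, on which $m_T=\rho t$ and $\varrho_T=r$. These metrics on $S^3$ have uniformly bounded geometry. In particular $W^2$ is a Banach algebra, embedded in $C^{0,1/2}$, with constants independent of $T$.

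At a given point of $S^3$, we call $\widehat H:=D_{\varrho_T}HD_{\varrho_T}$ the \emph{normalization} of $H$. By Proposition \ref{cap}, the normalization of $H[u_T]$ is bounded with all its derivatives, and the entries of $H[u_T]$ satisfy
\begin{equation}\label{lower}
a\geq c_1/\varrho_T\ \ \mbox{where}\ \sigma\leq T-C,\qquad b\geq c_1\varrho_T\ \ \mbox{where}\ \sigma\geq-T+C.
\end{equation}

Consider, at each point, the matrices $H$ whose normalization lies within a small fixed distance of that of $H[u_T]$. For these we have $b-a<-1$ where $\sigma\leq-1$, and $b-a>1$ where $\sigma\geq1$. This follows from \eqref{lower} for large $|\sigma|$, and from the convergence $u_T\to\rho t$ for bounded $\sigma$. By \eqref{lower} again, $G^-_j(H)$ vanishes unless $\sigma\leq-T+C$, and $G_j^+(H)$ vanishes unless $\sigma\geq T-C$.

Using Proposition \ref{cap}(iv), we conclude that on this set $F_{T,c}(H)$ has uniformly bounded derivatives of every order, as a function of the point, of $\widehat H$ and of $c$, for $|c|\leq1$. Its derivative in $\widehat H$ is uniformly positive if the fixed distance and $|c|$ are small enough.

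It follows from this and \eqref{norm} that the map
\[
\mathcal N(v,c):=F_{T,c}\big(H[u_T+m_Tv]\big)
\]
is $C^1$ from a ball of fixed radius in $W^4\times\R^{2n}$ to $W^2$, and that
\begin{equation}\label{lip}
\|D\mathcal N(v,c)-D\mathcal N(0,0)\|\leq C\big(\|v\|_{W^4}+|c|\big).
\end{equation}
Here and below, all spaces consist of even functions on $S^3$.

The error $\mathcal N(0,0)$ is supported in $\{|\sigma|\leq1\}$. There $u_T=\rho t+O(e^{-T})$ and $F_{T,0}=F_\infty+O(e^{-2T})$, with all derivatives. Hence
\begin{equation}\label{err}
\|\mathcal N(0,0)\|_{W^2}\leq Ce^{-T}.
\end{equation}

\subsection{Correction to an exact solution}

\begin{lem}\label{inv}
For large $T$, the operator $D\mathcal N(0,0)$ has a right inverse $\mathcal R$ of norm at most $Ce^{T/4}$.
\end{lem}

\begin{proof}
Write $D\mathcal N(0,0)(v,c)=L_Tv+\sum c_j^\pm G_j^\pm(H[u_T])$. Let $L^-$ be the operator $L$ transported by $B$ to $\{\sigma\leq T/2\}$, and let $L^+$ be its image under the exchange of $z$ and $w$. Then $L_T=L^\pm$ where $\pm\sigma\geq1$. The operator $L_\infty$ is invariant under the exchange, so on $\{|\sigma|\leq T/2\}$ the coefficients of $L_T$, $L^-$ and $L^+$ all differ from those of $L_\infty$ by $O(e^{-T/2})$.

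We first work with the weighted norms
\[
\|\varrho_T^{1/8}f\|_{W^2}\qquad\mbox{and}\qquad\|\varrho_T^{1/8}v\|_{W^4}+e^{-T/8}|c^-|+e^{T/8}|c^+|.
\]
On $\{\sigma\leq T/2\}$ they correspond, up to the common factor $e^{-T/8}$, to the norms of Proposition \ref{onto} with $\omega=\frac18$. On $\{\sigma\geq-T/2\}$ they correspond, up to the factor $e^{T/8}$, to those with $\omega=-\frac18$.

Given $f$, apply that proposition to $\vartheta(\sigma)f$ and to $(1-\vartheta(\sigma))f$, each on its own copy of $\mathcal X$. Call the results $(v^-,c^-)$ and $(v^+,c^+)$. Put
\[
v:=\xi^-v^-+\xi^+v^+,\qquad\xi^\mp:=\vartheta(\pm8\sigma/T-3).
\]
The cutoff $\xi^-$ equals $1$ for $\sigma\leq T/4$ and vanishes for $\sigma\geq T/2$, and $\xi^+$ is its mirror image. Therefore
\[
D\mathcal N(0,0)(v,c)-f=\sum_\pm\Big([L^\pm,\xi^\pm]v^\pm+(L_T-L^\pm)(\xi^\pm v^\pm)\Big).
\]
The weighted norm of the right side is at most $C/T$ times that of $f$. A Neumann series now gives a right inverse which is bounded, uniformly in $T$, in the weighted norms. The weights lie between $C^{-1}e^{-T/8}$ and $Ce^{T/8}$, and the lemma follows.
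\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{lip}, \eqref{err} and Lemma \ref{inv}, the map $f\mapsto f-\mathcal N(\mathcal Rf)$ has Lipschitz constant $O(e^{-T/2})$ on a ball of radius $Ce^{-T}$ in $W^2$, and it maps this ball into itself. Its fixed point gives $(v,c)$ with
\begin{equation}\label{small}
\mathcal N(v,c)=0,\qquad\|v\|_{W^4}+|c|\leq Ce^{-3T/4}.
\end{equation}
Put $u:=u_T+m_Tv$ and $\K:=H[u](S^3)$. Then $F_{T,c}=0$ and $DF_{T,c}>0$ on $\K$. Since $v\in C^{2,1/2}$, the function $u$ is smooth away from the origin. On $\{|\sigma|\leq1\}$ the matrix $H[u]$ is close to $H[\rho t]$, so it is not constant.

We claim that $\K$ has negative chords when $T$ is large. If not, then along a sequence $T\to\infty$ there are values $H\neq H'$, taken at points $\zeta$ and $\zeta'$ with $\varrho_T(\zeta)\leq\varrho_T(\zeta')$, such that $\det(H-H')\geq0$. We pass to subsequences freely.

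Suppose first that $\varrho_T(\zeta')/\varrho_T(\zeta)\to\infty$. Then $T-\sigma(\zeta)$ and $T+\sigma(\zeta')$ tend to infinity. By \eqref{lower} and \eqref{small},
\[
a\geq\frac{c_1}{2\varrho_T(\zeta)}>\frac{C}{\varrho_T(\zeta')}\geq a',\qquad b'\geq\frac{c_1}2\varrho_T(\zeta')>C\varrho_T(\zeta)\geq b.
\]
Hence $\det(H-H')<0$, a contradiction.

Suppose next that the ratio is bounded, so that the two points remain at bounded distance from each other. We normalize both matrices, and the operator, at $\zeta$. If $\zeta$ stays at bounded distance from one of the two axes, the normalized matrices converge to two values of $H[u_*]$, up to a fixed linear change of variables. Otherwise they converge to two points of $\K_\infty$. In either case the limits lie in a set with negative chords, so they coincide. Near the common limit, the normalized operators converge in $C^1$ to the corresponding transform of $F_*$, or to $F_\infty$. This contradicts Lemma \ref{near}, and the claim is proved.

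Fix a large $T$. Lemma \ref{extend} provides a uniformly elliptic $F\in C^\infty(\Hm)$ with $F(H[u])=0$ in $\C^2\setminus\{0\}$. By homogeneity $u\in C^{1,1}(\C^2)$, so $u$ is a viscosity solution in all of $\C^2$. If $u$ were twice differentiable at the origin, it would be a quadratic form, and $H[u]$ would be constant.
\end{proof}

\subsection{Perturbations of the solution}

\begin{proof}[Proof of Theorems \ref{logthm} and \ref{anal}]
Keep $T$ and $(v,c)$ as in the previous proof. By \eqref{lip}, \eqref{small} and Lemma \ref{inv}, $D\mathcal N(v,c)$ has a bounded right inverse. By the contraction principle, every map sufficiently close to $\mathcal N$ in $C^1$ near $(v,c)$ therefore has a zero close to $(v,c)$.

The function $h:=\re(zw)\log|\zeta|$ is even. Since $\re(zw)$ is pluriharmonic, $H[h]$ is invariant under dilations, and so it is a smooth function on $S^3$. On a large closed ball of $\Hm$, approximate $F_{T,0}$ and each $G_j^\pm$ in $C^4$ by even polynomials. Let $P_{\tilde c}$ be the resulting approximation of $F_{T,\tilde c}$. If the approximations are good enough and $|\delta|$ is small, the map
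\[
(\tilde v,\tilde c)\mapsto P_{\tilde c}\big(H[u_T+m_T\tilde v+\delta h]\big)
\]
has a zero $(\tilde v,\tilde c)$ as close to $(v,c)$ as we wish.

The function $\tilde u:=u_T+m_T\tilde v+\delta h$ solves a polynomial equation in $\C^2\setminus\{0\}$, which is elliptic along $\tilde u$. Hence $\tilde u$ is real analytic there. The compact set $H[\tilde u](S^3)$ has negative chords if the perturbation is small enough. Indeed, offending pairs for a sequence of perturbations tending to zero would converge, along a subsequence, to a single point of $\K$, contrary to Lemma \ref{near}.

By Lemma \ref{extend}, $\tilde u$ solves a smooth, uniformly elliptic equation \eqref{eq} away from the origin. It belongs to $W^{2,p}_{\rm loc}(\C^2)$ for every $p<\infty$, so it is a viscosity solution in $\C^2$.

For $\delta=0$, the function $\tilde u$ is homogeneous and $H[\tilde u]$ is not constant. For $\delta\neq0$ we have $\tilde u(0)=0$ and $D\tilde u(0)=0$, while $\tau^{-2}\tilde u(\tau,\tau)$ is unbounded as $\tau\to0$. So $\tilde u$ is not $C^{1,1}$ near the origin.
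\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS1} S.~N. Armstrong, B.~Sirakov and C.~K. Smart, Fundamental solutions of homogeneous fully nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{ASS2} S.~N. Armstrong, B.~Sirakov and C.~K. Smart, Singular solutions of fully nonlinear elliptic equations and applications, \emph{Arch. Ration. Mech. Anal.} 205 (2012).

\bibitem{Ar} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).

\bibitem{Bo} J.-M. Bony, Principe du maximum dans les espaces de Sobolev, \emph{C. R. Acad. Sci. Paris} 265 (1967).

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, AMS Colloquium Publications 43, 1995.

\bibitem{Co} T.~C. Collins, $C^{2,\alpha}$ estimates for nonlinear elliptic equations of twisted type, \emph{Calc. Var. Partial Differential Equations} 55 (2016).

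\bibitem{D} S.~K. Donaldson, Two-forms on four-manifolds and elliptic equations, in \emph{Inspired by S.~S. Chern}, World Scientific, 2006; arXiv:math/0607083.

\bibitem{HNY} Q.~Han, N.~Nadirashvili and Y.~Yuan, Linearity of homogeneous order-one solutions to elliptic equations in dimension three, \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem{Ka} N.~Kapouleas, Complete constant mean curvature surfaces in Euclidean three-space, \emph{Ann. of Math.} 131 (1990).

\bibitem{K} S.~Kim, Singular solutions for fully nonlinear elliptic PDE: four dimensions suffice, arXiv:2612.22467.

\bibitem{LM} R.~B. Lockhart and R.~C. McOwen, Elliptic differential operators on noncompact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 12 (1985).

\bibitem{Mo} C.~B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966, Chapter 6.

\bibitem{NTV} N.~Nadirashvili, V.~Tkachev and S.~Vl\u{a}du\c{t}, A non-classical solution to a Hessian equation from Cartan isoparametric cubic, \emph{Adv. Math.} 231 (2012).

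\bibitem{NV1} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, Nonclassical solutions of fully nonlinear elliptic equations, \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{NV2} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, Homogeneous solutions of fully nonlinear elliptic equations in four dimensions, \emph{Comm. Pure Appl. Math.} 66 (2013); arXiv:1201.1022.

\bibitem{Ni} L.~Nirenberg, On nonlinear elliptic partial differential equations and H\"older continuity, \emph{Comm. Pure Appl. Math.} 6 (1953).

\bibitem{SW} J.~Streets and M.~Warren, Evans--Krylov estimates for a nonconvex Monge--Amp\`ere equation, \emph{Math. Ann.} 365 (2016); arXiv:1410.2911.

\bibitem{TWWY} V.~Tosatti, Y.~Wang, B.~Weinkove and X.~Yang, $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry, \emph{Calc. Var. Partial Differential Equations} 54 (2015); arXiv:1402.0554.

\end{thebibliography}

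\end{document}
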